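\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{pro}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{fed}[theorem]{Definition}
\newtheorem{exa}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Epi}{\operatorname{Epi}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\ku}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ot}{\otimes}

\begin{document}

\title[Congruence subgroups of $\Aut(F_n)$]{Stable homology of congruence
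subgroups of $\Aut(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the stable homology of $\Aut(F_n)$ with coefficients in the
permutation module of homomorphisms to an arbitrary finite group $G$, away
from the primes dividing $|G|$. It follows that the stabilizer of an
epimorphism $F_n\to G$ has the homology of $\Aut(F_n)$ with
$\Z[1/|G|]$-coefficients in a linear range, and that the rational homology of
the level $\ell$ subgroup vanishes in each positive degree when $n$ is large.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $F_n$ be the free group on $x_1,\dots,x_n$ and set $A_n=\Aut(F_n)$. A
{\it standard congruence subgroup} of $A_n$ is a subgroup of the form
\[
\Gamma(\pi)=\{\gamma\in A_n:\pi\circ\gamma=\pi\},
\]
where $\pi:F_n\to G$ is an epimorphism onto a finite group. The {\it level
$\ell$ subgroup} $A_n(\ell)$ is the kernel of the map $A_n\to\GL_n(\Z/\ell)$.

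By a theorem of Borel \cite{Bo}, a congruence subgroup of $\SL_n(\Z)$ has the
same rational homology as $\SL_n(\Z)$ in degrees that are small with respect
to $n$. The stable homology of $A_n$ was determined by Galatius \cite{Ga}. It
coincides with that of the symmetric groups, so that
\begin{align}\label{eqn:galatius}
H_j(A_n;\Q)=0\qquad\text{for } j>0 \text{ and } n\gg j.
\end{align}
Hence the counterpart of Borel's theorem would say that \eqref{eqn:galatius}
persists for congruence subgroups.

Here we prove this for both families above. We assemble the homology groups of
all the stabilizers $\Gamma(\pi)$ into a module over a commutative ring, and
we localize this module. The localization is computed with two resolutions.
One is indexed by elements of $F_n$ and the other by systems of spheres in a
3-manifold.

The range depends on $G$ only through the following number. Let $c(G)$ be the
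least $c\geq0$ such that, for all subgroups $H\subseteq G$ and all $n\geq c$,
the set $\Epi(F_n,H)$ is nonempty and $A_n$ acts transitively on it. One has
$c(G)\leq 2\log_2|G|$, see Lemma \ref{lem:c}. We can now state the main
result.

\begin{theorem}\label{thm-standard}
Let $\pi:F_n\to G$ be an epimorphism onto a finite group and let $j\geq 0$.
Assume that $n\geq (c(G)+3)(j+1)$.
\begin{enumerate}\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}
\item The inclusion induces an isomorphism
\[
H_j\big(\Gamma(\pi);\Z[1/|G|]\big)\simeq H_j\big(A_n;\Z[1/|G|]\big).
\]
\item If $j>0$ and $\Gamma(\pi)\subseteq\Gamma\subseteq A_n$, then
$H_j(\Gamma;\Q)=0$. The same holds for the image of $\Gamma$ in $\Out(F_n)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Set $\ku=\Z[1/|G|]$; the notation is that of \S\ref{sec:systems}. As
$n\geq c(G)$, Shapiro's lemma identifies our map with the degree $n$ part of
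$\cH_j(Y)\to\cH_j(\ku)$. By Proposition \ref{pro:stability}, neither side
changes in this degree when $t$ is inverted. Now
$\cH_j(Y)[t^{-1}]\simeq\cH_j(X)_G$ by Corollary \ref{cor:support}, and
$\cH_j(X)_G\simeq\cH_j(\ku)[t^{-1}]$ by Proposition \ref{pro:vanishing}.

(b) We have $H_j(A_n;\Q)=0$ by \eqref{eqn:galatius} and Proposition
\ref{pro:stability}. So $H_j(\Gamma(\pi);\Q)=0$ by (a), and this space
surjects onto $H_j(\Gamma;\Q)$ because the index is finite. Let
$\overline\Gamma\subseteq\Out(F_n)$ be the image of $\Gamma$ and let
$\Gamma'\supseteq\Gamma$ be its full preimage. The fibre of
$B\Gamma'\to B\overline\Gamma$ is a finite graph with Euler characteristic
$1-n\neq0$. Thus the transfer \cite{BG} shows that $H_j(\Gamma';\Q)=0$
surjects onto $H_j(\overline\Gamma;\Q)$.
\end{proof}

If $G$ is solvable and all its subgroups are generated by $d$ elements, then
$c(G)\leq d+1$ by \cite{Du}. For instance, the range $n\geq5(j+1)$ works for
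all cyclic groups at once.

\subsection{Level $\ell$ subgroups}
The group $A_n(\ell)$ is the stabilizer of $F_n\to(\Z/\ell)^n$. The target
grows with $n$, so this group lies outside the range of Theorem
\ref{thm-standard}. Still, the question can be reduced to that theorem.

\begin{theorem}\label{thm-level}
Let $\ell\geq2$ and $j\geq1$. Then $H_j(A_n(\ell);\Q)=0$ for all sufficiently
large $n$.
\end{theorem}

\begin{proof}
Take $m$ as in Proposition \ref{pro:level} and set $G=(\Z/\ell)^{2m}$. The
module $\C\Hom(F_n,G)$ is a direct sum of modules induced from the groups
$\Gamma(\pi)$, where $\pi$ maps onto a subgroup of $G$. By Theorem
\ref{thm-standard} (b), its $j$th homology is zero for large $n$. Hence
$H_j(A_n(\ell);\C)=0$ by Proposition \ref{pro:level}.
\end{proof}

The case $j=1$ of Theorem \ref{thm-level} is due to Satoh \cite{Sa}, and the
case $j=2$ to Day and Putman \cite{DP}. The statement in all degrees was
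expected, see \cite{DP,P2}, and Putman proved its analogue for mapping class
groups in \cite{P2}. For $j=1$, the rational vanishing for every subgroup of
finite index follows from property (T) when $n\geq6$ \cite{KKN}. We know of no
earlier result in arbitrary degree for $\Gamma(\pi)$, even for cyclic $G$. The
stable homology of $A_n$ with polynomial or algebraic coefficients is studied
in \cite{DV,MPPR}, but our coefficients are not of that kind.

The ring of orbits and its Koszul complex, which give the range, are adapted
from the work of Ellenberg, Venkatesh and Westerland on Hurwitz spaces
\cite{EVW}. A comparable stability theorem for mapping class groups is in
\cite{P1}. The idea of finding the stable value by localizing at this ring,
one subgroup at a time, comes from Landesman and Levy \cite{LL}. Their
computation of the localization is different from ours.

We do not determine the stable homology at the primes dividing $|G|$. Nor do
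we treat the kernel of the action of $A_n$ on $\Hom(F_n,G)$ when $G$ is not
abelian.

\medskip

The paper is laid out in the following way. Notation and the topological
results that we quote are in \S\ref{sec:pre}. In \S\ref{sec:strategy} we
divide the proof of Theorem \ref{thm-standard} into three steps and carry out
the first two. The third one occupies \S\ref{sec:spheres}. In
\S\ref{sec:level} we deal with the level $\ell$ subgroups.

\section{Preliminaries}\label{sec:pre}

We fix a finite group $G$ and a commutative ring $\ku$, and we write $c=c(G)$.
If $S$ is a set, then $\ku S$ is the free $\ku$-module on $S$. The group $A_n$
acts on $\Hom(F_n,G)=G^n$ by $\gamma\cdot\pi=\pi\circ\gamma^{-1}$. We regard
$A_m\times A_n$ as a subgroup of $A_{m+n}$, with $A_n$ acting on the last $n$
generators.

\subsection{Nielsen moves}
The next argument is standard, cf.~\cite{Gi}.

\begin{lem}\label{lem:c}
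$c(G)\leq2\log_2|G|$.
\end{lem}

\begin{proof}
Set $\lambda=\lfloor\log_2|G|\rfloor$ and let $H\subseteq G$. Chains of
subgroups have length at most $\lambda$. So every generating set of $H$ has a
generating subset with at most $\lambda$ elements. Fix generators
$h_1,\dots,h_\lambda$ of $H$, and consider a generating $n$-tuple with
$n\geq2\lambda$. After a permutation, its first $\lambda$ entries generate
$H$. Multiplying the other entries by words in these, we turn them into
$h_1,\dots,h_\lambda,1,\dots,1$. Then we use the $h_i$ to make the first
$\lambda$ entries trivial.
\end{proof}

\subsection{Coefficient systems}\label{sec:systems}
Set $X_n=\ku\Hom(F_n,G)$, so that $X_m\ot X_n=X_{m+n}$.

\begin{fed}
A {\it system} is a sequence $M=(M_n)_{n\geq0}$ of $\ku A_n$-modules with
$A_m\times A_n$-equivariant maps $M_m\ot X_n\to M_{m+n}$, which make
$\bigoplus_nM_n$ a right module over $\bigoplus_nX_n$. We set
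\[
\cH_q(M)=\bigoplus_{n\geq0}H_q(A_n;M_n),\qquad
\cH(M)=\bigoplus_{q\geq0}\cH_q(M).
\]
The {\it degree} of an element always refers to the index $n$.
\end{fed}

\begin{exa}
The sequence $X=(X_n)$ is a system, and $Y=(\ku\Epi(F_n,G))_n$ is a subsystem.
The augmentation maps $X$ onto the constant system $\ku$. We denote its kernel
by $X^\circ$.
\end{exa}

The ring $B=\cH_0(X)$ has a basis given by the orbits of tuples. It is
commutative, since $A_n$ contains the permutations of the generators. It is
generated by the classes $[g]$, $g\in G$, which have degree one. The cross
product makes each $\cH_q(M)$ a graded $B$-module. We set
\[
t=[1],\qquad \beta=\prod_{g\in G}[g].
\]

\begin{lem}\label{lem:B}
The map $t:B_n\to B_{n+1}$ is bijective for $n\geq c$. There is a ring
isomorphism
\[
B[t^{-1}]\simeq\prod_{H\subseteq G}\ku[t^{\pm1}],
\]
with one factor for each subgroup $H$. The $H$-component of $[g]$ is $t$ if
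$g\in H$, and $0$ otherwise.
\end{lem}

\begin{proof}
For $n\geq c$, the orbits in $G^n$ correspond to the subgroups that they
generate. This proves the first claim. It also gives a basis $(b_K)_K$ of the
degree zero part of $B[t^{-1}]$, with $b_Kb_{K'}=b_{\langle K,K'\rangle}$.
Send $b_K$ to the function on subgroups whose value at $H$ is $1$ if
$K\subseteq H$ and $0$ otherwise. This is a ring map with a unitriangular
matrix, hence an isomorphism.
\end{proof}

Accordingly, $\cH(M)[t^{-1}]=\bigoplus_H\cH(M)_H$. Observe that
\begin{align}\label{eqn:top}
\cH(M)_G=\cH(M)[\beta^{-1}],\qquad \cH(\ku)_G=\cH(\ku)[t^{-1}].
\end{align}
As localization is exact, a short exact sequence of systems gives a long exact
sequence of the modules $\cH_q(-)_H$.

\begin{lem}\label{lem:resolution}
Let $\cdots\to C_1\to C_0\to M\to0$ be an exact sequence of systems. If
$\cH(C_p)_H=0$ for all $p$, then $\cH(M)_H=0$.
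\end{lem}

\begin{proof}
Localize the first quadrant spectral sequence
$\cH_q(C_p)\Rightarrow\cH_{p+q}(M)$.
\end{proof}

\subsection{The complex of splittings}\label{sec:W}
Let $W_n$ be the semi-simplicial set whose set of $(p-1)$-simplices is
$A_n/A_{n-p}$, $1\leq p\leq n$. Its $i$th face map is given by the permutation
that moves the $i$th of the last $p$ generators in front of the other $p-1$,
followed by the projection to $A_n/A_{n-p+1}$. We use the following result of
\cite[\S 5.2]{RW}, which rests on \cite{HV}:
\begin{align}\label{eqn:W}
W_n\text{ is }\tfrac{n-3}{2}\text{-connected.}
\end{align}

\subsection{Groupoids}\label{sec:groupoids}
Isomorphisms of groupoids are always required to be the identity on objects.
We write $\Hom(\Pi,G)$ for the set of functors from a groupoid $\Pi$ to $G$.
Each object $v$ of $\Pi$ gives an action of $G$ on this set, the {\it action
at $v$}. Namely,
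\[
(g\cdot\pi)(a)=g_{w'}\,\pi(a)\,g_w^{-1}\qquad\text{for an arrow }a:w\to w',
\]
where $g_v=g$ and $g_w=1$ for $w\neq v$. The actions at different objects
commute with each other and with $\Aut(\Pi)$.

\subsection{Sphere systems}\label{sec:sphere-systems}
Let $N_{m,s}$ be the connected sum of $m$ copies of $S^1\times S^2$ with
$s\geq1$ open balls removed. We attach to it its fundamental groupoid, with
one object for each boundary sphere. A {\it sphere system} is a possibly empty
collection of disjoint embedded spheres, taken up to isotopy, no two of which
are parallel, and none of which bounds a ball or is parallel to the boundary.
It is {\it simple} if all its complementary pieces are simply connected.

We write $N_n=N_{n,1}$, we call $0$ the object given by its boundary, and we
identify $F_n$ with the group of loops at $0$. We view $N_{m+n}$ as the
boundary connected sum of $N_m$ and $N_n$. The following facts are due to
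Laudenbach \cite{La} and Hatcher \cite{Ha}; see also \cite{CHKV}.

\begin{itemize}
\item[(S1)] Every automorphism of the groupoid of $N_{m,s}$ is induced by a
diffeomorphism that fixes the boundary. The diffeomorphisms fixing the
boundary and inducing the identity act trivially on isotopy classes of
co-oriented spheres. In particular $A_n$ acts on these classes in $N_n$.
\item[(S2)] A sphere system is determined by the isotopy classes of its
spheres. The systems containing a given one $\tau$ correspond to the choices
of a system in each piece of the manifold cut along $\tau$.
\item[(S3)] The poset of simple systems in $N_{m,s}$ is contractible.
\end{itemize}
For $m\geq1$ the poset in (S3) is the spine of the outer space of graphs with
$s$ leaves. For $m=0$ it has a least element, the empty system.

Let $\tau$ be a sphere system in $N_n$. We denote by $\Pi_\tau$ the groupoid
of $N_n$ cut along $\tau$, which need not be connected. Its objects are $0$
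and the two sides of each sphere. By van Kampen's theorem, identifying the two
sides of each sphere produces a connected groupoid whose group of loops at $0$
is $F_n$. This gives a homomorphism $\Aut(\Pi_\tau)\to A_n$.

\begin{lem}\label{lem:stabilizer}
This homomorphism is an isomorphism onto the subgroup of $A_n$ that fixes each
sphere of $\tau$ together with its co-orientations.
\end{lem}

\begin{proof}
The image is as stated by (S1) and (S2). Let $f$ be in the kernel and
represent it by a diffeomorphism. Choose the lift to the universal cover of
$N_n$ that fixes one boundary sphere. It commutes with the deck
transformations, so it preserves every boundary sphere. It acts on the tree
dual to the preimage of $\tau$, and fixes the vertices that contain boundary
spheres. These vertices span the tree, because no sphere of $\tau$ bounds a
ball. Hence the action on the tree is trivial. An arrow of $\Pi_\tau$ is the
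$F_n$-orbit of a pair of boundary spheres of one piece of the cover. Therefore
$f$ is the identity.
\end{proof}

\section{Stable homology via localization}\label{sec:strategy}

We want to compare $\cH(Y)$ with $\cH(\ku)$. We do so in three stages, of
which only the last one needs a hypothesis on $\ku$.

\medskip\noindent
\texttt{Step 1.} We show that $t$ acts bijectively on $\cH_q(X)$ from an
explicit degree on.

\medskip\noindent
\texttt{Step 2.} We show that every $[g]$ acts invertibly on
$\cH(Y)[t^{-1}]$.

\medskip\noindent
\texttt{Step 3.} We show that $\cH(X^\circ)[\beta^{-1}]=0$ when $|G|$ is
invertible in $\ku$.

\subsection{On step 1}
Let $P=\bigoplus_{n\geq0}P_n$ be a graded $B$-module. We say that $P$ is {\it
$d$-stable} if $t:P_n\to P_{n+1}$ is bijective for all $n\geq d$. Consider the
complex with terms $P\ot\ku G^p$, $p\geq0$, and differential
\begin{align}\label{eqn:koszul}
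\partial\big(z\ot(g_1,\dots,g_p)\big)=\sum_{i=1}^p(-1)^{i-1}\,
z[g_i]\ot(g_1,\dots,\widehat{g_i},\dots,g_p).
\end{align}
We give $P_m\ot\ku G^p$ the degree $m+p$, and we denote by $K_p(P)_n$ the
$p$th homology in degree $n$.

\begin{lem}\label{lem:koszul}
\begin{enumerate}\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}
\item If $P$ is $d$-stable, then $K_p(P)_n=0$ for $n\geq d+p+1$.
\item If $K_0(P)_n=K_1(P)_n=0$ for all $n>h$, then $P$ is $(h+c)$-stable.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The map $z\ot(g_1,\dots,g_p)\mapsto z\ot(1,g_1,\dots,g_p)$ is a homotopy
between multiplication by $t$ and zero. On the other hand, if $n\geq d+p+1$,
then $t$ is bijective on the terms of degree $n$ in positions $p-1$, $p$ and
$p+1$. So $t:K_p(P)_n\to K_p(P)_{n+1}$ is both zero and bijective.

(b) The vanishing of $K_0$ says that $P$ is generated in degrees $\leq h$.
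Choose a free module, generated in degrees $\leq h$, that maps onto $P$. Let
$P'$ be its quotient by the submodule generated by the relations of degree
$\leq h$. Then $P'\to P$ is surjective, and it is bijective in degrees
$\leq h$.

Let $n>h$ and assume that it is bijective in degrees $<n$. The map
$P_{n-1}\ot\ku G\to P'_n$ is surjective, and it vanishes on
$\partial(P_{n-2}\ot\ku G^2)$. As $K_1(P)_n=0$, this last submodule is the
whole kernel of $P_{n-1}\ot\ku G\to P_n$. Thus $P'_n\simeq P_n$.

So $P$ is the cokernel of a map between free modules generated in degrees
$\leq h$. These are $(h+c)$-stable by Lemma \ref{lem:B}, hence so is $P$.
\end{proof}

\begin{pro}\label{pro:stability}
Set $d_q=(c+3)(q+1)-2$. The modules $\cH_q(X)$, $\cH_q(Y)$ and $\cH_q(\ku)$
are $d_q$-stable.
\end{pro}

\begin{proof}
Sorting homomorphisms by their image gives a decomposition of $\cH_q(X)$ that
is preserved by $t$. The summands for the images $G$ and $\{1\}$ are
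$\cH_q(Y)$ and $\cH_q(\ku)$. So it is enough to treat $\cH_q(X)$.

Fix $n$. Tensor the augmented chain complex of $W_n$ with $X_n$, placing the
$(p-1)$-simplices in position $p\geq0$, and take the homology of $A_n$. By
Shapiro's lemma we get a spectral sequence with
\[
E^1_{p,q}=H_q(A_{n-p};X_n)=\cH_q(X)_{n-p}\ot\ku G^p.
\]
The description of the faces in \S\ref{sec:W} shows that $d^1$ is the
differential \eqref{eqn:koszul}. Hence $E^2_{p,q}=K_p(\cH_q(X))_n$. By
\eqref{eqn:W}, $E^\infty_{p,q}=0$ whenever $n\geq2(p+q)+1$.

We argue by induction on $q$. The case $q=0$ is Lemma \ref{lem:B}. Let
$q\geq1$ and $p\in\{0,1\}$. Set $h=d_{q-1}+3$ and assume that $n>h$. As
$h\geq3q+1\geq2q+2$, we have $E^\infty_{p,q}=0$.

No differential $d^r$ with $r\geq2$ leaves the position $(p,q)$. The one that
arrives there starts at a subquotient of $K_{p+r}(\cH_{q-r+1}(X))_n$. This
group is zero by induction and Lemma \ref{lem:koszul} (a), since
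\[
d_{q-r+1}+p+r+1\leq d_{q-1}+4\leq n.
\]
Therefore $E^2_{0,q}=E^2_{1,q}=0$ for all $n>h$. By Lemma \ref{lem:koszul}
(b), the module $\cH_q(X)$ is $(h+c)$-stable, and $h+c=d_q$.
\end{proof}

\subsection{On step 2}

\begin{pro}\label{pro:support}
If $H$ is a proper subgroup of $G$, then $\cH(Y)_H=0$.
\end{pro}

\begin{proof}
Let $Z_{p,n}$ be the permutation $A_n$-module on the tuples
\[
(\pi,w_0,\dots,w_p),\qquad \pi\in\Epi(F_n,G),\quad w_i\in F_n,\quad
\pi(w_i)\notin H.
\]
We make $Z_p=(Z_{p,n})_n$ a system by extending $\pi$ to the new generators
and keeping the $w_i$. The alternating sum of the maps that omit one $w_i$
defines a complex $Z_\bullet\to Y$. For each $\pi$ the set of admissible $w$
is nonempty, so this complex is a resolution of $Y$. By Lemma
\ref{lem:resolution}, it suffices to see that $\cH(Z_p)_H=0$.

By Shapiro's lemma, $\cH(Z_p)$ is spanned by classes $z$ that come from the
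homology of the stabilizer $S\subseteq A_n$ of some tuple
$(\pi,w_0,\dots,w_p)$. Let $\gamma\in A_{n+1}$ fix $x_1,\dots,x_n$ and send
$x_{n+1}$ to $x_{n+1}w_0$. It commutes with $S$, because $S$ fixes $w_0$.
Moreover
\[
\gamma\cdot\big((\pi,1),w_0,\dots,w_p\big)=\big((\pi,g),w_0,\dots,w_p\big),
\qquad g=\pi(w_0)^{-1}\notin H.
\]
Inner automorphisms act trivially on homology, so $zt=z[g]$. On the
$H$-component, $t$ is invertible and $[g]$ is zero. Hence the $H$-component of
$z$ vanishes.
\end{proof}

\begin{cor}\label{cor:support}
The inclusion $Y\subseteq X$ induces $\cH(Y)[t^{-1}]\simeq\cH(X)_G$.
\end{cor}

\begin{proof}
We have just seen that $\cH(Y)[t^{-1}]=\cH(Y)_G$. Appending all the elements
of $G$ to a tuple makes it generate $G$, so $\beta$ annihilates $\cH(X/Y)$.
Then $\cH(X/Y)_G=0$ by \eqref{eqn:top}, and $\cH(Y)_G\simeq\cH(X)_G$.
\end{proof}

\section{Cutting along spheres}\label{sec:spheres}

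Throughout this section $|G|$ is invertible in $\ku$. We resolve $X^\circ$ by
modules that are induced from stabilizers of sphere systems. These stabilizers
are automorphism groups of groupoids, so we begin with those.

\subsection{Groupoids with several objects}
Fix $s\geq2$. Let $\Pi_m$ be a connected groupoid with objects $0,\dots,s-1$
whose vertex groups are free of rank $m$. It is unique up to isomorphism. Let
$\cG$ be the category of pairs $(\Pi,\pi)$, where $\Pi$ is such a groupoid, of
any finite rank, and $\pi\in\Hom(\Pi,G)$. The morphisms are the isomorphisms
of groupoids that are compatible with $\pi$. Thus
\[
H_*(\cG;\ku)=\bigoplus_{m\geq0}H_*\big(\Aut(\Pi_m);\ku\Hom(\Pi_m,G)\big).
\]

For $g\in G$ and $v\in\{0,1\}$, let $L^v_g:\cG\to\cG$ be the functor that
freely adjoins a loop at $v$ and gives it the value $g$. Let $T_g:\cG\to\cG$
be the action of $g$ at the object $1$. Up to natural isomorphism, each
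$L^0_h$ commutes with all of these functors. We write $\beta$ also for the
operator $\prod_hL^0_h$ on homology.

\begin{lem}\label{lem:groupoid}
Each $T_g$ acts as the identity on $H_*(\cG;\ku)[\beta^{-1}]$.
\end{lem}

\begin{proof}
Naturally isomorphic functors induce the same map on homology. So it is enough
to prove that $L^1_gT_g\simeq L^1_g$, and that $L^1_g$ acts invertibly on the
localization.

Let $\Pi'$ be $\Pi$ with a new loop $y$ at $1$. Set $y_1=y$, and let $y_v$ be
the identity arrow of $v$ for $v\neq1$. The rule
\[
\kappa(a)=y_{w'}\,a\,y_w^{-1},\qquad a:w\to w',
\]
defines an automorphism $\kappa$ of $\Pi'$ that fixes $y$ and is natural in
$\Pi$. If $\pi'$ extends $\pi$ by $y\mapsto g$, then $\pi'\circ\kappa$ extends
$g\cdot\pi$ by $y\mapsto g$. This is the required isomorphism
$L^1_gT_g\simeq L^1_g$.

Next, let $\cG_p$ be the category of tuples $(\Pi,\pi,a_0,\dots,a_p)$, where
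the $a_i$ are arrows $0\to1$ of $\Pi$. The set of such arrows is nonempty.
Hence the free modules on its powers resolve the constant functor $\ku$ on
$\cG$, and there is a first quadrant spectral sequence
\[
E^1_{p,q}=H_q(\cG_p;\ku)\Longrightarrow H_{p+q}(\cG;\ku).
\]
The functors $L^0_h$ and $L^1_g$ lift to the $\cG_p$ and commute with omitting
an arrow. So they act on the spectral sequence.

Now $\cG_p$ is the disjoint union of the subcategories on which $\pi(a_0)$
takes a given value $h\in G$. On such a subcategory, replacing the new loop
$y$ at $1$ by the loop $a_0^{-1}ya_0$ at $0$ gives a natural isomorphism
\[
L^1_g\simeq L^0_{h^{-1}gh}.
\]
The right-hand side is a factor of $\beta$. Thus $L^1_g$ is invertible on
$E^1[\beta^{-1}]$, and therefore on $H_*(\cG;\ku)[\beta^{-1}]$.
\end{proof}

\subsection{The idempotent of a sphere}
Let $\tau$ be a sphere system in $N_n$. Each $\sigma\in\tau$ gives an action
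of $G\times G$ on $\Hom(\Pi_\tau,G)$, at the two sides of $\sigma$. The
diagonal subgroups together form a group $G^\tau$. It acts freely, and its set
of orbits is $\Hom(F_n,G)$. Taking orbit sums, we obtain
\begin{align}\label{eqn:cut}
X_n\simeq\big(\ku\Hom(\Pi_\tau,G)\big)^{G^\tau}.
\end{align}

Let $e_+$ and $e_-$ be the averaging operators of $G$ at the two sides of
$\sigma$. They preserve the right-hand side of \eqref{eqn:cut}. They agree on
it, since each of them coincides there with $e_+e_-$.

\begin{fed}
We denote by $E_\sigma$ the resulting idempotent of $X_n$. We set
\[
V_\tau=\Big(\prod_{\sigma\in\tau}(1-E_\sigma)\Big)X_n.
\]
\end{fed}

Cutting along a further sphere does not alter the action at the sides of
$\sigma$. So $E_\sigma$ depends only on $\sigma$, and the idempotents of the
spheres in a system commute. Each $E_\sigma$ preserves the augmentation, hence
$V_\tau\subseteq X^\circ_n$ when $\tau\neq\emptyset$. Also,
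$\gamma E_\sigma\gamma^{-1}=E_{\gamma\sigma}$ for $\gamma\in A_n$. If $\sigma$
is regarded as a sphere in $N_{n+n'}$, then its idempotent becomes
$E_\sigma\ot1$ on $X_n\ot X_{n'}$.

\begin{lem}\label{lem:simple}
If $\Delta$ is a simple system in $N_n$, then the kernel of
$\prod_{\sigma\in\Delta}E_\sigma$ is $X^\circ_n$.
\end{lem}

\begin{proof}
The vertex groups of $\Pi_\Delta$ are trivial. Hence the product of the copies
of $G$ acting at the objects other than $0$ is transitive on
$\Hom(\Pi_\Delta,G)$. So $\prod_\sigma E_\sigma$ sends each $\pi$ to the
average of all the elements of $\Hom(F_n,G)$.
\end{proof}

\subsection{The resolution}
A {\it $p$-tuple} in $N_n$ is a sequence $(\sigma_0,\dots,\sigma_p)$ of
co-oriented spheres, with repetitions allowed, whose underlying spheres form a
sphere system $\tau$. We set
\[
C_{p,n}=\bigoplus_{(\sigma_0,\dots,\sigma_p)}V_\tau,
\]
the sum being over all $p$-tuples in $N_n$. Omitting one $\sigma_i$ can only
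enlarge $V_\tau$. The alternating sum of the resulting inclusions makes
$C_{\bullet,n}$ a complex of $A_n$-modules, augmented to $X^\circ_n$. The
inclusions $N_n\subset N_{n+n'}$ make $C_\bullet=(C_{\bullet,n})_n$ a complex
of systems.

\begin{pro}\label{pro:exact}
$C_\bullet$ is a resolution of $X^\circ$.
\end{pro}

\begin{proof}
Fix $n$ and let $\cP$ be the poset of simple systems in $N_n$. For
$\Delta\in\cP$, let $C^\Delta_\bullet\subseteq C_{\bullet,n}$ be the
subcomplex given by the tuples with $\tau\subseteq\Delta$.

We first check that $C^\Delta_\bullet$ resolves $X_n^\circ$. For
$S\subseteq\Delta$, let $U_S\subseteq X_n$ be the submodule on which
$E_\sigma=0$ for $\sigma\in S$ and $E_\sigma=1$ for
$\sigma\in\Delta\setminus S$. Then $X_n=\bigoplus_SU_S$, and
\[
V_\tau=\bigoplus_{S\supseteq\tau}U_S,\qquad
X^\circ_n=\bigoplus_{S\neq\emptyset}U_S,
\]
the last equality by Lemma \ref{lem:simple}. Thus $C^\Delta_\bullet$ is the
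direct sum, over $S\neq\emptyset$, of $U_S$ tensored with the complex of all
sequences of co-oriented spheres from $S$. This last complex resolves $\ku$,
and the claim follows.

Now form the double complex
\[
D_{k,p}=\bigoplus_{\Delta_0\subsetneq\dots\subsetneq\Delta_k}C_p^{\Delta_0},
\]
where the sum is over the chains in $\cP$. Its homology in the $p$-direction
is the chain complex of $\cP$ with coefficients in $X^\circ_n$. By (S3), the
augmentation from the total complex to $X^\circ_n$ is a quasi-isomorphism.

In the $k$-direction, a given $p$-tuple contributes the chain complex, with
coefficients in $V_\tau$, of the poset of simple systems that contain $\tau$.
By (S2), this poset is the product of the posets of simple systems of the
pieces of $N_n$ cut along $\tau$. It is contractible by (S3). So the map from
the total complex to $C_{\bullet,n}$ is also a quasi-isomorphism. It is
compatible with the augmentations, and this completes the proof.
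\end{proof}

\subsection{On step 3}

\begin{pro}\label{pro:vanishing}
$\cH(X^\circ)_G=0$. Hence the augmentation induces an isomorphism
$\cH(X)_G\simeq\cH(\ku)[t^{-1}]$.
\end{pro}

\begin{proof}
By Lemma \ref{lem:resolution}, Proposition \ref{pro:exact} and
\eqref{eqn:top}, it is enough to show that each class in $\cH(C_p)$ is
annihilated by a power of $\beta$. By Shapiro's lemma and Lemma
\ref{lem:stabilizer}, we may assume that the class comes from
$H_*(\Aut(\Pi_\tau);V_\tau)$ for some $p$-tuple with underlying system $\tau$.

Consider the component of $\Pi_\tau$ that contains $0$. As
$\tau\neq\emptyset$, it has $s\geq2$ objects. So it is isomorphic to some
$\Pi_m$, and its object $1$ is a side of a sphere $\sigma\in\tau$. Let $\Pi'$
be the union of the other components, and set $U=\ku\Hom(\Pi',G)$. Then
\[
\Aut(\Pi_\tau)=\Aut(\Pi_m)\times\Aut(\Pi'),\qquad
\ku\Hom(\Pi_\tau,G)=\ku\Hom(\Pi_m,G)\ot U.
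\]
Multiplication by $[g]$ adjoins a loop at $0$ with value $g$. It leaves $\Pi'$
and $U$ unchanged, and on the first factor it is $L^0_g$.

Let $e$ be the averaging operator at the object $1$, and set
$R_m=(1-e)\,\ku\Hom(\Pi_m,G)$. Under \eqref{eqn:cut}, $E_\sigma$ is the
restriction of $e$. Hence $V_\tau$ is a direct summand of $R_m\ot U$. It is
cut out by averaging operators at the s objects other than $0$, so the splitting
is equivariant and compatible with adjoining loops at $0$. Therefore it
suffices to prove that
\begin{align}\label{eqn:last}
\Big(\bigoplus_{m\geq0}
H_*\big(\Aut(\Pi_m)\times\Aut(\Pi');R_m\ot U\big)\Big)[\beta^{-1}]=0.
\end{align}
By Lemma \ref{lem:groupoid}, $e$ acts as the identity on
$H_*(\cG;\ku)[\beta^{-1}]$. That is,
\[
\Big(\bigoplus_{m\geq0}H_*(\Aut(\Pi_m);R_m)\Big)[\beta^{-1}]=0.
\]
As $U$ is a free $\ku$-module, \eqref{eqn:last} follows by localizing the
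Hochschild--Serre spectral sequence for the projection onto $\Aut(\Pi')$.

The second assertion comes from the exact sequence
$0\to X^\circ\to X\to\ku\to0$ and \eqref{eqn:top}.
\end{proof}

\section{The level $\ell$ subgroups}\label{sec:level}

Fix $\ell\geq2$ and $j\geq1$. The quotient $Q_n=A_n/A_n(\ell)$ is the group of
matrices in $\GL_n(\Z/\ell)$ with determinant $\pm1$. It acts on
$H_j(A_n(\ell);\C)$.

Putman and Sam \cite{PS} proved that these representations form a finitely
generated module over their category $\mathrm{VIC}(\Z/\ell,\pm1)$. We only
need the following consequence: there is $m$ such that, for all $n\geq m$, the
$Q_n$-module $H_j(A_n(\ell);\C)$ is generated by the image of
$H_j(A_m(\ell);\C)$.

\begin{pro}\label{pro:level}
Let $m$ be as above, $n>m$ and $G=(\Z/\ell)^{2m}$. If
$H_j(A_n;\C\Hom(F_n,G))=0$, then $H_j(A_n(\ell);\C)=0$.
\end{pro}

\begin{proof}
Suppose that $H_j(A_n(\ell);\C)$ has an irreducible quotient $\rho$. As $Q_n$
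is finite,
\begin{align}\label{eqn:nonzero}
H_j(A_n;\rho^*)\simeq\big(H_j(A_n(\ell);\C)\ot\rho^*\big)_{Q_n}\neq0.
\end{align}

The copy of $A_{n-m}$ that acts on the last $n-m$ generators commutes with
$A_m(\ell)$. So its image $Q_{n-m}\subseteq Q_n$ fixes the image of
$H_j(A_m(\ell);\C)$. Hence $\rho$ has a nonzero $Q_{n-m}$-fixed vector, and so
does $\rho^*$. Thus $\rho^*$ is a direct summand of $\C(Q_n/Q_{n-m})$.

Set $V=(\Z/\ell)^n$ and $V^*=\Hom(V,\Z/\ell)$. The group $Q_{n-m}$ is the
stabilizer of the first $m$ vectors of the standard basis of $V$ together with
the first $m$ vectors of the dual basis. So $\C(Q_n/Q_{n-m})$ is a direct
summand of $\C(V^m\times(V^*)^m)$. The Fourier transform gives an isomorphism
of $Q_n$-modules $\C V\simeq\C V^*$, whence
\[
\C\big(V^m\times(V^*)^m\big)\simeq\C\big((V^*)^{2m}\big)=\C\Hom(F_n,G).
\]
Therefore $\rho^*$ is a direct summand of $\C\Hom(F_n,G)$, and
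\eqref{eqn:nonzero} contradicts the hypothesis.
\end{proof}

\begin{rem}
By \cite{Du}, $c(G)\leq2m+1$ for $G=(\Z/\ell)^{2m}$. Hence Theorem
\ref{thm-level} holds for $n\geq(2m+4)(j+1)$, where $m=m(j,\ell)$ is the
degree of generation provided by \cite{PS}.
\end{rem}

\end{document}
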